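# First-Price Auctions Are Zero-Sum in Disguise: Learning, Collusion and Computation with Asymmetric Bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-price auctions with any number of bidders whose private values are independent but not identically distributed. Suppose densities are bounded and each value falls below the price floor with positive probability. We prove that bidders who independently run online gradient ascent converge to the Bayes–Nash equilibrium in the last iterate. Convergence is exact under priority tie-breaking, and holds up to a discretization error under every other rule. We also prove that, with continuous bids or priority tie-breaking, this equilibrium is the only strategic-form correlated equilibrium. A quantitative version shows that no-swap-regret agents cannot collude without paying each other. Finally, with no assumption on the priors beyond independence, we give a polynomial-time equilibrium algorithm for discrete auctions with priority tie-breaking and an FPTAS for continuous bids.

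## 1. Introduction

Kolumbus, Halpern and Tardos [15] show that payments between learning agents can make a first-price auction collusive. Their benchmark is that learners without payments end up at the competitive outcome, and they work with fixed values, where such a benchmark is available. In the advertising markets that motivate them, values are random, private and asymmetric. For that model three prior questions have been open. Do independent learners reach equilibrium? Can they collude without payments? Can the equilibrium even be computed efficiently?

### Best previous results

*Fixed values.* Correlated equilibria are mixtures of Nash equilibria, whereas coarse correlated equilibria can be collusive [10]. Mean-based and gradient dynamics are analyzed in [16, 9, 2].

*Learning with private values.* Uniqueness of the Bayes–Nash equilibrium under regularity conditions is classical [18, 19]. The monotonicity and Minty conditions behind standard convergence proofs fail [4], and the positive results concern symmetric bidders.

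- Feng et al. [11] treat mean-based learners with uniform priors after a long exploration phase.
- Ahunbay and Bichler [1] prove uniqueness of coarse correlated equilibrium for a common strictly concave prior and symmetric play. They give collusive examples for other priors.
- Bürgermeister et al. [5] give numerical evidence that tighter relaxations contract to the equilibrium for two symmetric bidders.
- Bichler, Hierhager and Höhener [3] prove last-iterate convergence of a gradient dynamic when all bidders share one prior, one strategy and one update. They leave independent learning open, even for identical priors.

*Computation.* The problem is PPAD-complete for subjective priors [12], for correlated priors [7], and for independent priors with a specially designed tie-breaking rule [8]. For independent priors, Chen and Peng [8] give a PTAS under uniform tie-breaking, and Wang, Shen and Zuo [21] give an algorithm for discrete values with ties broken by value. Efficient algorithms are known for identical priors [13]. To our knowledge no FPTAS was known for asymmetric bidders, and [7] describes the independent case as wide open.

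### The idea

A bidder's winning probability is a product of her rivals' bid distribution functions. Divide each distribution function by its equilibrium counterpart. The product of these ratios equals 1 at both ends of the bid range, so the product rule gives a conservation law. With suitable weights, it cancels all interaction between the bidders and leaves only each bidder's pull toward equilibrium. In logarithmic coordinates, the same product structure makes the interaction constant-sum.

## 2. Model and results

There are $n\ge2$ bidders with independent values $v_i\sim F_i$ on $[0,1]$. The bid set $B\subseteq[0,1]$ has a least element $r$, the floor. Under a *strategy*, a bidder abstains if $v<r$ and otherwise bids, possibly at random, in $B\cap[r,v]$. The highest bidder wins and pays her bid.

A *tie-breaking rule* chooses among the highest bidders with probabilities that depend only on the bids. Under *priority* tie-breaking, the rule used in [15], the lowest index wins. "Equilibrium" means Bayes–Nash equilibrium, and strategies that agree for almost every value are identified.

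Theorems 1 and 2 and Corollary 3 use the following assumption.

**(A)** We have $0<r<1$. Each $F_i$ is $L$-Lipschitz on $[0,1]$, where $L\ge1$ and an atom at $0$ is allowed. Each $\gamma_i:=F_i(r)$ is positive.

Put $\Gamma=\prod_i\gamma_i$. For full-support priors with bounded densities, any positive floor satisfies (A). Throughout, $C$ denotes constants depending only on $n,L,\Gamma$.

Under (A), we take $B$ to be either $[r,1]$ or a finite set $r=b_1<\dots<b_m<1$ with $m\ge2$. In the finite case put $b_{m+1}=1$ and
$$\delta_k=b_{k+1}-b_k,\qquad d=\min_{k<m}\delta_k,\qquad \delta=\max_{k\le m}\delta_k .$$
We call $\delta$ the *mesh*. The interval $[r,1]$ has mesh $0$.

For a profile $\beta$, let $X_i(b)$ be the probability that $i$ abstains or bids at most $b$, and set
$$\operatorname{dist}(\beta,\beta')^2=\sum_i\int_r^1\big(X_i(b)-X_i'(b)\big)^2\,db .$$
For finite $B$ write $x_{ik}=X_i(b_k)$ and $x_{i0}=\gamma_i$.

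We will show that the priority auction on a finite $B$ has a unique equilibrium $\beta^B$. We will also show that the auction on $[r,1]$ has a unique equilibrium $\beta^c$, the same for all tie-breaking rules.

### Learning

A monotone strategy on a finite $B$ is given by thresholds in
$$K=\{\tau\in\mathbb R^{m-1}:\ \tau_1\le\dots\le\tau_{m-1},\ \ b_{k+1}\le\tau_k\le1\}.$$
The bidder bids above $b_k$ exactly when $v>\tau_k$. If bid $b_k$ wins with probability $h_k$, the gain to value $v$ from raising it by one step is
$$\Delta_k(v;h)=(v-b_{k+1})h_{k+1}-(v-b_k)h_k .$$

Values are drawn afresh in each round. After round $t$, each bidder learns the probability $\hat h^t_k$ that $b_k$ would have won against the realized competing bids. Under priority tie-breaking this amounts to learning the minimum winning bid. She then updates, using Euclidean projection:
$$\tau^{t+1}=\operatorname{Proj}_K\Big(\tau^t-\eta_t\big(\Delta_k(\tau^t_k;\hat h^t)\big)_{k<m}\Big).\tag{1}$$
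This is the threshold form of online gradient ascent due to Kumar, Schneider and Sivan [17]. It uses no knowledge of any prior.

**Theorem 1 (independent learners converge).** Assume (A). Let all bidders run (1) from arbitrary initial points, with $\eta_t\to0$ and $\sum_t\eta_t=\infty$. Let $\beta^t$ be the profile in round $t$.

(a) Under priority tie-breaking on any finite $B$, we have $\mathbb E\operatorname{dist}(\beta^t,\beta^B)^2\to0$. Convergence is almost sure if $\sum_t\eta_t^2<\infty$. If $g$ denotes the bid distributions of $\beta^B$ and $\eta_t=2/(\Gamma d(t+1))$, then for $t\ge2$
$$\mathbb E\sum_{i,k}(x^t_{ik}-g_{ik})^2\le\frac{48\,nL^2}{\Gamma^3d^4\,t}.$$

(b) Under any tie-breaking rule, on a grid with all $\delta_k=\delta$,
$$\limsup_{t\to\infty}\ \mathbb E\operatorname{dist}(\beta^t,\beta^c)^2\le C\delta^{1/6}.$$

### Collusion

An *$\varepsilon$-correlated equilibrium* ($\varepsilon$-CE) is a random profile $\beta$, independent of the values, such that no bidder gains more than $\varepsilon$ in expectation by playing $\varphi(\beta_i)$ instead of $\beta_i$, for any measurable $\varphi$. This is the strategic-form notion of [14]. If agents have average swap regret at most $\varepsilon$ over strategies, then the profile of a uniformly random round is an $\varepsilon$-CE.

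**Theorem 2 (correlation does not help).** Assume (A), and let $\beta$ be an $\varepsilon$-CE.

(a) Under priority tie-breaking on any finite $B$,
$$\mathbb E\operatorname{dist}(\beta,\beta^B)^2\le14\,nL^{4/3}\Gamma^{-2}\varepsilon^{1/3}.$$

(b) Under any tie-breaking rule, on a bid set of mesh $\delta\ge0$,
$$\mathbb E\operatorname{dist}(\beta,\beta^c)^2\le C(\varepsilon+\delta)^{1/6}.$$

Moreover, $\beta^B$ and $\beta^c$ are the only exact correlated equilibria of their respective auctions.

Now allow payments as in [15]: after each round, agent $i$ pays agent $j$ an amount $p_{ij}\in[0,M]$ that depends on the bids.

**Corollary 3 (collusion must be paid for).** Assume (A), with any tie-breaking rule and mesh $\delta$. Suppose each agent has average swap regret at most $\varepsilon$ in expected utility net of payments. Then the average expected revenue is within $C(\varepsilon+\pi+\delta)^{1/12}$ of the revenue of $\beta^c$, where $\pi=2(n-1)M$.

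If no payment depends on the payer's own bid, as in the first-price policy of [15], then $\pi$ can instead be the largest average expected amount that any agent receives.

### Computation

An *$\varepsilon$-equilibrium* is a profile in which every bid used by every value is within $\varepsilon$ of optimal for that value.

**Theorem 4 (efficient computation).** The following hold without (A). In particular, atoms and $r=0$ are allowed.

(a) Given a finite bid set and finitely supported priors, written in binary, an $\varepsilon$-equilibrium of the priority auction can be computed in time polynomial in the input size and $\log(1/\varepsilon)$.

(b) For $B=[r,1]$, any tie-breaking rule and arbitrary priors given by oracles for the $F_i$, an $\varepsilon$-equilibrium can be computed in time polynomial in $n$, $1/\varepsilon$ and the bit-length of $r$ and of the oracle answers.

## 3. The key inequalities

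In this section (A) holds, $B$ is finite, and ties are broken by priority. Bid $b_k$ of bidder $i$ then wins with probability
$$H_{ik}(x)=\prod_{j<i}x_{j,k-1}\prod_{j>i}x_{jk}\ \ge\ \Gamma/\gamma_i .$$
For any array $z$, telescoping over $i$ gives the discrete product rule
$$\sum_iH_{ik}(z)\,(z_{ik}-z_{i,k-1})=\prod_jz_{jk}-\prod_jz_{j,k-1}.\tag{2}$$

We also use the single-crossing inequality
$$(v-b)(v'-b')<(v-b')(v'-b)\qquad\text{for } b'<b<v<v'.\tag{3}$$
Suppose all winning probabilities are positive. Then, on any bid set, (3) shows that every optimal bid of a value is at most every optimal bid of a higher value. So best responses are monotone, and are unique outside a countable set of values.

For finite $B$, dominated convergence shows that the bid distributions of the best responses depend continuously on $x$. Brouwer's theorem therefore gives an equilibrium. Fix one, call it $\beta^B$, let $g$ be its bid distributions, and put $H^*_{ik}=H_{ik}(g)$.

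### 3.1 One bidder

Fix a bidder and drop the index $i$. Her equilibrium utility is $U(v)=\max_k(v-b_k)H_k^*$ for $v\ge r$.

She may leave some bids unused. To handle these, we raise their winning probabilities until they become just optimal. Fix $v_0\in[r,1)$ with $F(v_0)=F(r)$; we take $v_0=r$ except in Section 5.2. Define
$$A_k=\inf\Big\{\frac{U(v)}{v-b_k}:\ v\in[v_0,1],\ v>b_k\Big\},\qquad \ell_k(v)=(v-b_k)A_k .$$
Then $\ell_k\le U$ on $[v_0,1]$. In particular $\ell_k\le1$ on $[0,1]$.

**Lemma 5.** We have $A_k\ge H_k^*$, with equality if $g_k>g_{k-1}$, and $A_1<\dots<A_m$. The points $\theta_k$ defined by $\ell_k(\theta_k)=\ell_{k+1}(\theta_k)$ satisfy $\theta\in K$, $\theta_k\ge v_0$ and $F(\theta_k)=g_k$.

*Proof.* The inequality $A_k\ge H_k^*$ is immediate.

The infimum is attained. If $b_k<v_0$, this follows from compactness. If $b_k\ge v_0$ and $k\ge2$, then $U(b_k)>0$, so the ratio blows up as $v\downarrow b_k$. If $k=1$ and $v_0=r$, the ratio equals $H_1^*$ on $(r,b_2]$. Call the minimizers *contact points* of $k$.

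Almost every value that bids $b_k$ in equilibrium exceeds both $v_0$ and $b_k$, and has $U(v)=(v-b_k)H_k^*$. Such a value is a contact point of $k$. So $A_k=H_k^*$ whenever $g_k>g_{k-1}$.

The affine function $\ell_{k+1}-\ell_k$ is negative at $b_{k+1}$. It is nonnegative at contact points of $k+1$, which exceed $b_{k+1}$. Hence its slope $A_{k+1}-A_k$ is positive and $\theta_k>b_{k+1}$. It is also nonpositive at contact points of $k$. So $\theta_k$ lies weakly above all contact points of $k$ and weakly below all those of $k+1$.

This gives $\theta\in K$ and $\theta_k\ge v_0$. It also shows that, almost surely, values that abstain or bid at most $b_k$ are at most $\theta_k$, and all other values are at least $\theta_k$. Thus $F(\theta_k)=g_k$. ∎

Note that $g_kA_k\ge\Gamma$. For $1\le k<m$ and $v\in[b_{k+1},1]$, define the weights and potentials
$$w_k(v)=\frac{F(v)/g_k-1}{\ell_k(v)},\qquad V_k(v)=\int_{\theta_k}^vw_k(u)\,du .$$
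For a bid distribution $x$ put $y_k=x_k/g_k$, so that $y_0=y_m=1$. Define
$$S(x;h)=\sum_{k=1}^{m-1}(y_k-1)\Big(\frac{h_{k+1}}{A_{k+1}}-\frac{h_k}{A_k}\Big)=\sum_{k=1}^m\frac{h_k}{A_k}\,(y_{k-1}-y_k).\tag{4}$$
The two forms agree by summation by parts.

**Lemma 6.**

(i) $w_k(b_{k+1})\le0\le w_k(1)$, and $w_k\ge w_{k+1}$ on $[b_{k+2},1]$ for $k\le m-2$.

(ii) $V_k(v)\ge(F(v)-g_k)^2/(2L)$.

(iii) If $\tau\in K$, $x_k=F(\tau_k)$ for $1\le k<m$, and $h\ge0$, then
$$\sum_{k<m}w_k(\tau_k)\,\Delta_k(\tau_k;h)\ \ge\ S(x;h)+\big(\min_kh_k\big)\sum_{k<m}\delta_kV_k(\tau_k).$$

*Proof.* (i) The first claim follows from $F(b_{k+1})\le F(\theta_k)=g_k\le1$. For the second there are three cases.

- If $F(v)>g_{k+1}$, then $v>\theta_k$, so $0<\ell_k(v)\le\ell_{k+1}(v)$. Also $F(v)/g_k-1\ge F(v)/g_{k+1}-1>0$.
- If $F(v)<g_k$, then $v<\theta_k$, so $\ell_k(v)\ge\ell_{k+1}(v)>0$. Also $0>F(v)/g_k-1\ge F(v)/g_{k+1}-1$.
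- Otherwise $w_k(v)\ge0\ge w_{k+1}(v)$.

In each case $w_k(v)\ge w_{k+1}(v)$.

(ii) The function $w_k$ has the sign of $F-g_k$, and $|w_k|\ge|F-g_k|\ge|F-g_k|\,F'/L$ almost everywhere. Integrate between $\theta_k$ and $v$.

(iii) Since $A_k/A_{k+1}=1-\delta_k/(\theta_k-b_k)$, we have
$$\frac{\Delta_k(v;h)}{\ell_k(v)}=\frac{h_{k+1}}{A_{k+1}}-\frac{h_k}{A_k}+\frac{h_{k+1}\,\delta_k\,(v-\theta_k)}{A_k(v-b_k)(\theta_k-b_k)} .$$
Set $v=\tau_k$, multiply by $y_k-1$, and sum over $k$. The first two terms give $S(x;h)$. The last term gives $h_{k+1}\delta_k$ times
$$\frac{(F(\tau_k)-F(\theta_k))(\tau_k-\theta_k)}{g_kA_k(\tau_k-b_k)(\theta_k-b_k)}\ \ge\ \frac{|F(\tau_k)-g_k|\,|\tau_k-\theta_k|}{g_kA_k(\min\{\tau_k,\theta_k\}-b_k)}\ \ge\ V_k(\tau_k).\qquad∎$$

### 3.2 The interaction cancels

**Lemma 7 (conservation law).** For every profile, $\sum_iS_i(x_i;H_i(x))\ge0$.

*Proof.* Use the second form of (4). If $A_{ik}>H^*_{ik}$, then $g_{ik}=g_{i,k-1}$, and so $y_{i,k-1}-y_{ik}\le0$. Replacing every $A_{ik}$ by $H^*_{ik}$ can therefore only decrease the sum. Since $H_{ik}(x)/H^*_{ik}=H_{ik}(y)$, identity (2) gives
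$$\sum_iS_i\ \ge\ \sum_{k=1}^m\Big(\prod_jy_{j,k-1}-\prod_jy_{jk}\Big)=1-1=0.\qquad∎$$

## 4. Correlated equilibria

### 4.1 Proof of Theorem 2(a)

Put $s=(L\varepsilon)^{1/3}$ and $\eta=\Gamma s^2/L$. We may assume $0<s\le1$, because $\operatorname{dist}^2\le n$ always, and an exact CE is an $\varepsilon$-CE for every $\varepsilon>0$.

**The deviation.** Suppose a bidder is recommended a strategy with bid distribution $x$. She instead plays the thresholds
$$\tau_k=\min\{v\in[b_{k+1},1]:\ F(v)+\eta w_k(v)\ge x_k\}.$$
By Lemma 6(i) the set contains $1$. It also contains $\tau_{k+1}$, since $w_k\ge w_{k+1}$ and $x_{k+1}\ge x_k$. So $\tau\in K$.

Strategies do not overbid, so $x_k\ge F(b_{k+1})\ge F(b_{k+1})+\eta w_k(b_{k+1})$. By continuity, equality holds at $\tau_k$. Writing $x'_k=F(\tau_k)$, we obtain
$$x_k-x_k'=\eta\,w_k(\tau_k).\tag{5}$$

**The deviation is small.** We claim that $|x_k-x_k'|\le s$.

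If $w_k(\tau_k)<0$, then $x_k'-x_k\le F(\tau_k)-F(b_{k+1})\le L(\tau_k-b_k)$. By (5), also $x_k'-x_k\le\eta/(\Gamma(\tau_k-b_k))$. Multiplying the two bounds gives $(x_k'-x_k)^2\le s^2$.

If $w_k(\tau_k)>0$, then $\tau_k>\theta_k\ge\dots\ge\theta_1$, so $\ell_k(\tau_k)\ge\ell_1(\tau_k)\ge(\tau_k-r)\Gamma/\gamma$. Also $F(\tau_k)-g_k\le L(\tau_k-r)$ and $g_k\ge\gamma$. Hence $\eta w_k(\tau_k)\le\eta L/\Gamma=s^2\le s$. This proves the claim.

**The gain.** Condition on the whole profile $\beta$, and let $h$ be the bidder's vector of winning probabilities. It is nondecreasing and lies in $[\Gamma,1]^m$. So each $\Delta_k(v;h)$ is nondecreasing in $v$.

A value $v$ that bids $b_j$ earns $(v-r)h_1+\sum_{k<j}\Delta_k(v;h)$. The gain from the deviation is therefore
$$\sum_{k<m}\mathbb E\Big[\Delta_k(v;h)\big(\mathbf 1\{v>\tau_k\}-\mathbf 1\{\text{recommended bid}>b_k\}\big)\Big]\ \ge\ \sum_{k<m}\Delta_k(\tau_k;h)\,(x_k-x_k').$$
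The inequality holds because the difference of indicators is nonnegative for $v>\tau_k$ and nonpositive otherwise. By (5) and Lemma 6, the gain is at least
$$\eta\Big(S(x';h)+\frac{\Gamma}{2L}\sum_k\delta_k(x_k'-g_k)^2\Big).$$

Both $h_k$ and $1/A_k$ are monotone in $k$, so $h_k/A_k$ has total variation at most $2/A_1\le2\gamma/\Gamma$. The first form of (4) then gives $S(x';h)\ge S(x;h)-2s/\Gamma$.

**Summing over bidders.** Let $\beta'$ be the profile of deviations. Sum the bound over $i$, apply Lemma 7, and take expectations:
$$n\varepsilon\ \ge\ \eta\Big(\frac{\Gamma}{2L}\,\mathbb E\operatorname{dist}(\beta',\beta^B)^2-\frac{2ns}{\Gamma}\Big).$$
So $\mathbb E\operatorname{dist}(\beta',\beta^B)^2\le6nLs/\Gamma^2$. Since $\operatorname{dist}(\beta,\beta')^2\le ns^2$, we conclude that
$$\mathbb E\operatorname{dist}(\beta,\beta^B)^2\le 12nLs/\Gamma^2+2ns^2\le14nLs/\Gamma^2 .$$

**The exact case.** If $\varepsilon=0$, then $x=g$ almost surely. Each bidder thus faces her equilibrium winning probabilities whatever she is recommended. So $\beta_i$ is almost surely the unique best response to them, which is $\beta_i^B$. In particular, the equilibrium is unique. ∎

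### 4.2 Other tie-breaking rules and continuous bids

Let $\beta$ be an $\varepsilon$-CE under any tie-breaking rule, on a bid set of mesh at most $a$, where $0<a\le1$. Let $u_i$ be bidder $i$'s payoff. Let $M_i$ be her highest competing bid, or $-\infty$ if there is none. Let $N_a$ be the event that some losing bid is within $a$ of the winning bid.

**Lemma 8.**

(i) Let $\alpha$ be any strategy with bids in $[r,1]$, chosen as a function of $\beta_i$. Then, with abstention contributing zero,
$$\mathbb E\big[(v_i-\alpha(v_i))\,\mathbf 1\{\alpha(v_i)\ge M_i-a\}\big]\le u_i+\varepsilon+2a .$$

(ii) $\Pr(N_a)\le C\sqrt{\varepsilon+a}$.

(iii) Round all bids down to any finite bid set $B'$ with floor $r$ and mesh at most $a$. The result is a $C\sqrt{\varepsilon+a}$-CE of the priority auction on $B'$.

*Proof.* (i) Consider the following deviation for values $v_i\ge r$. If $v_i-\alpha(v_i)>2a$, bid a point of $B$ in $(\alpha(v_i)+a,\ \alpha(v_i)+2a]$. Otherwise bid $r$. This earns at least the left side minus $2a$, and at most $u_i+\varepsilon$.

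(ii) Let $E_i$ be the event that $i$ loses with a bid of at least $M_i-a$. Taking $\alpha=\beta_i$ in (i) gives
$$\mathbb E[(v_i-\beta_i(v_i))\mathbf 1_{E_i}]\le\varepsilon+2a .$$
If $E_i$ occurs and $v_i-\beta_i(v_i)\le s$, then $v_i\in[M_i-a,M_i+s]$. Since $v_i$ is independent of $M_i$, this has probability at most $L(a+s)$. So $\Pr(E_i)\le L(a+s)+(\varepsilon+2a)/s$. Take $s=\sqrt{\varepsilon+a}$ and sum over $i$.

(iii) Outside $N_a$, rounding keeps the winner and does not raise her price. So bidder $i$ earns at least $u_i-\Pr(N_a)$ after rounding. A deviating bid wins the rounded auction only if it is at least $M_i-a$. By (i), any deviation earns at most $u_i+\varepsilon+2a$. ∎

**Existence of $\beta^c$.** Existence is classical, but Lemma 8 gives a short proof. Take priority equilibria on grids whose mesh tends to $0$. They are monotone, so by Helly's theorem a subsequence converges pointwise to a profile $\beta^c$.

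By (ii) and Fatou's lemma, $\beta^c$ has a tie for the highest bid with probability at most $C\sqrt a$ for every $a>0$, hence with probability $0$. The payoffs therefore converge to those of $\beta^c$, whatever the tie-breaking rule. By (i) and Fatou's lemma, no deviation from $\beta^c$ gains more than $2a$, for every $a>0$. So $\beta^c$ is an equilibrium.

**Proof of Theorem 2(b).** We may assume $\varepsilon+\delta\le1$. Take $a\in(0,1]$ with $a\ge\varepsilon+\delta$, and a grid $B'$ of mesh at most $a$.

Round both $\beta$ and $\beta^c$ down to $B'$. Each moves by at most $na$ in squared distance. By Lemma 8(iii) and Theorem 2(a), each rounded profile is within $Ca^{1/6}$ of $\beta^{B'}$ in expected squared distance. Hence $\mathbb E\operatorname{dist}(\beta,\beta^c)^2\le Ca^{1/6}$. Let $a$ decrease to $\varepsilon+\delta$.

If $\varepsilon=\delta=0$, the bid distributions are almost surely those of $\beta^c$. Uniqueness of best responses then gives $\beta=\beta^c$ almost surely, as in Section 4.1. ∎

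**Proof of Corollary 3.** A deviation changes an agent's net transfer by at most $2(n-1)M$. If her outgoing payments do not depend on her own bid, a deviation lowers her net transfer by at most the amount she was receiving. In either case, the profile of a random round is an $(\varepsilon+\pi)$-CE of the auction without payments.

The revenue of a profile is $r(1-\Gamma)+\int_r^1(1-\prod_iX_i(b))\,db$, which is $\sqrt n$-Lipschitz with respect to dist. Apply Theorem 2(b) and Jensen's inequality. ∎

## 5. Convergence of learning

We use the potential $V(\tau)=\sum_kV_k(\tau_k)$. Potentials whose gradients respect the constraints have been used to analyze projected gradient dynamics in other settings; see [2] and its references.

The gradient of $V$ is $w(\tau)=(w_k(\tau_k))_k$. Since $g_kA_k\ge\Gamma$ and $\tau_k-b_k\ge d$, it is $\Lambda$-Lipschitz on $K$ with $\Lambda=2L/(\Gamma d^2)$.

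**Lemma 9.** One step $\tau\mapsto\tau^+=\operatorname{Proj}_K(\tau-\eta\hat\Delta)$ of (1) satisfies
$$V(\tau^+)\le V(\tau)-\eta\langle w(\tau),\hat\Delta\rangle+3\Lambda\eta^2 .$$

*Proof.* The vector $\hat h\in[0,1]^m$ is nondecreasing, and
$$\hat\Delta_k=(\tau_k-b_{k+1})(\hat h_{k+1}-\hat h_k)-\delta_k\hat h_k .$$
So $\hat\Delta$ is a difference of two nonnegative vectors, each with sum at most $1$. Hence $\|\hat\Delta\|^2\le2$ and $\|\tau^+-\tau\|^2\le2\eta^2$.

By Lemma 6(i), the direction $-w(\tau^+)$ respects every constraint of $K$ that is tight at $\tau^+$. So $\tau^+-s\,w(\tau^+)\in K$ for small $s>0$. Optimality of the projection then gives
$$\langle w(\tau^+),\tau^+-\tau\rangle\le-\eta\langle w(\tau^+),\hat\Delta\rangle\le-\eta\langle w(\tau),\hat\Delta\rangle+2\Lambda\eta^2 .$$
Finally, $V(\tau^+)-V(\tau)\le\langle w(\tau^+),\tau^+-\tau\rangle+\frac\Lambda2\|\tau^+-\tau\|^2$. ∎

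### 5.1 Proof of Theorem 1(a)

Let $W_t$ be the sum of the bidders' potentials in round $t$, and put $c=\Gamma d$. Given the past, the mean of $\hat h_i^t$ is the vector $h_i^t$ of true winning probabilities, whose entries are at least $\Gamma$. Since $\Delta_k$ is linear in $h$, Lemmas 9 and 6(iii) give
$$\mathbb E[W_{t+1}\mid\text{past}]\le(1-c\eta_t)W_t-\eta_t\sum_iS_i(x_i^t;h_i^t)+3n\Lambda\eta_t^2.\tag{6}$$

Under priority tie-breaking, the sum is nonnegative by Lemma 7. Since $\eta_t\to0$ and $\sum\eta_t=\infty$, it follows that $\mathbb EW_t\to0$.

Suppose also that $\sum\eta_t^2<\infty$. Then $W_t+3n\Lambda\sum_{s\ge t}\eta_s^2$ is a nonnegative supermartingale, as in [20]. It converges almost surely, and its limit must be $0$.

For $\eta_t=2/(c(t+1))$, put $Q=12n\Lambda/c^2$. Then (6) gives
$$\mathbb EW_{t+1}\le\frac{t-1}{t+1}\,\mathbb EW_t+\frac{Q}{(t+1)^2}.$$
By induction, $\mathbb EW_t\le Q/t$ for $t\ge2$.

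Lemma 6(ii) gives $\sum_{i,k}(x_{ik}^t-g_{ik})^2\le2LW_t$, and all three claims follow. ∎

The convergence claims also hold if bidder $i$ uses steps $\kappa_i\eta_t$ for constants $\kappa_i>0$. It suffices to divide her potential by $\kappa_i$.

### 5.2 Proof of Theorem 1(b)

Put $\rho=\sqrt\delta$, $\kappa=\rho/\Gamma$ and $v_0=r+\rho$. We may assume $\kappa\le1/2$ and $v_0<1$. Otherwise the claim follows from $\operatorname{dist}^2\le n(1-r)$.

Let $\tilde F_i(v)=F_i(\max\{v,v_0\})$, which moves all values below $v_0$ to $0$. Apply Section 3 to the priority auction with priors $\tilde F_i$, using this $v_0$. In this proof $g,H^*,A,\theta,S,W_t$ refer to that auction, and $\tilde x$ denotes the bid distributions of the current thresholds under $\tilde F$.

Inequality (6) still holds, with $\tilde x$ in place of $x$ and $c=\Gamma\delta$. We need a replacement for Lemma 7. Put $P_k=\prod_j\tilde x_{jk}$ and $G_k=\prod_jg_{jk}\ge\Gamma$.

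**Step 1: $A_{ik}\,g_{ik}\ge(1-\kappa)G_k$.** Take $v\in[v_0,1]$ with $v>b_k$.

If $v-b_k\le\Gamma\rho$, then $U_i(v)\ge\Gamma(v-r)\ge v-b_k$, so the ratio defining $A_{ik}$ is at least $1$.

Otherwise $v-b_k>\Gamma\rho\ge2\delta$, so $k<m$. Considering the bid $b_{k+1}$ gives
$$\frac{U_i(v)}{v-b_k}\ge\Big(1-\frac{\delta}{\Gamma\rho}\Big)H^*_{i,k+1}\ge(1-\kappa)\frac{G_k}{g_{ik}} .$$

**Step 2: approximate conservation.** Let $\tilde h$ be the winning probabilities under the priors $\tilde F$ and the actual tie-breaking rule. For every rule,
$$\tilde h_{ik}\,\tilde x_{i,k-1}\ge P_{k-1},\qquad\sum_i\tilde h_{ik}(\tilde x_{ik}-\tilde x_{i,k-1})=P_k-P_{k-1}.$$
The equality holds because both sides are the probability that the winning bid is $b_k$. In the second form of (4), split
$$y_{i,k-1}-y_{ik}=\tilde x_{i,k-1}\Big(\frac1{g_{i,k-1}}-\frac1{g_{ik}}\Big)-\frac{\tilde x_{ik}-\tilde x_{i,k-1}}{g_{ik}}.\tag{7}$$

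The first term is nonzero only when $A_{ik}=H^*_{ik}$. By (2) with $z=1/g$, the first terms contribute at least $P_{k-1}(1/G_{k-1}-1/G_k)$ when summed over $i$. By Step 1, the second terms contribute at least $-(1+2\kappa)(P_k-P_{k-1})/G_k$. Therefore
$$\sum_iS_i(\tilde x_i;\tilde h_i)\ \ge\ \sum_k\Big(\frac{P_{k-1}}{G_{k-1}}-\frac{P_k}{G_k}\Big)-\frac{2\kappa}\Gamma=-\frac{2\kappa}\Gamma .$$

Changing the priors affects the bids only when some value lies in $[r,v_0]$. So $|h_{ik}-\tilde h_{ik}|\le nL\rho$. By (7), $\sum_k|y_{i,k-1}-y_{ik}|/A_{ik}\le2/\Gamma$. Hence $\sum_iS_i(\tilde x_i;h_i)\ge-C\rho$.

**Step 3: conclusion.** Inequality (6) now gives $\limsup_t\mathbb EW_t\le C\rho/\delta$.

Let $\beta^\theta$ be the profile with thresholds $\theta$ under the true priors. Since $\theta_{ik}\ge v_0$, its bid distributions equal $g_{ik}$ for $k\ge1$. Lemma 6(ii) and $|x_{ik}-\tilde x_{ik}|\le L\rho$ give
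$$\limsup_t\ \mathbb E\operatorname{dist}(\beta^t,\beta^\theta)^2\le C\rho .$$

Consider $\beta^\theta$ in the priority auction with the true priors. Almost every value above $v_0$ is within $2nL\rho$ of optimal, and values below $v_0$ can earn at most $\rho$. So $\beta^\theta$ is a deterministic $2nL\rho$-CE. Theorem 2(a) gives $\operatorname{dist}(\beta^\theta,\beta^B)^2\le C\delta^{1/6}$, and Theorem 2(b) gives $\operatorname{dist}(\beta^B,\beta^c)^2\le C\delta^{1/6}$. The triangle inequality completes the proof. ∎

## 6. Equilibrium as a linear program

We now drop assumption (A).

### 6.1 Proof of Theorem 4(a)

First suppose that each bidder abstains with probability $q_{i0}>0$. List her values that are at least $r$ as $v_{i1}<v_{i2}<\cdots$. Define
$$q_{it}=F_i(v_{it}),\qquad\mu_{it}=\log(q_{it}/q_{i,t-1}),\qquad\mu_i=\sum_t\mu_{it}=\log(1/q_{i0}).$$
Call $k$ *admissible* for $(i,t)$ if $b_k<v_{it}$, and put $c_{itk}=\log(v_{it}-b_k)$. If $v_{it}=r$, declare only $k=1$ admissible and put $c_{it1}=0$.

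**An auxiliary game.** Player $(i,t)$ splits the mass $\mu_{it}$ into parts $z_{itk}\ge0$ over her admissible $k$. Let $Z$ be the polytope of all such $z$, and write $z_{ik}=\sum_tz_{itk}$. Action $k$ pays
$$f_{itk}(z)=c_{itk}-\sum_{j<i}\sum_{l\ge k}z_{jl}-\sum_{j>i}\sum_{l>k}z_{jl}.$$
This is a finite game with mixed strategies $z_{it\cdot}/\mu_{it}$, so it has a Nash equilibrium.

Of any two bids by different bidders, exactly one beats the other. So the interaction is constant-sum:
$$\sum_{i,t,k}z_{itk}f_{itk}(z)=\langle c,z\rangle-\sum_{i<j}\mu_i\mu_j .$$
As for zero-sum polymatrix games [6], consider the linear program
$$\min\ \sum_{i,t}\mu_{it}\lambda_{it}-\langle c,z\rangle+\sum_{i<j}\mu_i\mu_j\quad\text{subject to}\quad z\in Z,\ \ \lambda_{it}\ge f_{itk}(z)\ \text{ for admissible }k.\tag{8}$$
Its objective equals $\sum z_{itk}(\lambda_{it}-f_{itk}(z))\ge0$. Hence its value is $0$, and its optimal $z$ are exactly the Nash equilibria of the auxiliary game. This holds for any costs $c$ and any positive masses $\mu$.

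**Equivalence with the auction.** Call $z$, or a strategy profile, *ordered* if no value of a bidder uses a higher bid than one used by a higher value of that bidder. By (3),
$$c_{itk}+c_{it'k'}<c_{itk'}+c_{it'k}\qquad\text{for } t<t',\ k'<k,\ k\text{ admissible for }(i,t).\tag{9}$$
So the equilibria of both games are ordered. Equilibria of the auction use only admissible bids, since all winning probabilities are positive.

Map $z$ to the profile in which
$$\Pr[v_{it}\text{ bids at most }b_k]=\frac{\exp\big(\sum_{l\le k}z_{itl}\big)-1}{\exp(\mu_{it})-1}.\tag{10}$$
This is a support-preserving bijection from $Z$ to the profiles that use admissible bids.

Let $z$ be ordered, and fix $i$ and $k$. If $i$ ever bids, there is a $t$ such that all lower values bid at most $b_k$ and all higher values bid more. Since $q_{it}-q_{i,t-1}=q_{i,t-1}(e^{\mu_{it}}-1)$, formula (10) gives
$$x_{ik}=q_{i,t-1}\exp\Big(\sum_{l\le k}z_{itl}\Big)=\exp\Big(-\sum_{l>k}z_{il}\Big).$$
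The last expression is also correct for $k=0$ and for a bidder who never bids. Therefore, for $v_{it}>r$,
$$f_{itk}(z)=\log\big((v_{it}-b_k)H_{ik}(x)\big),$$
which is the logarithm of the auction utility. Thus **(10) is a bijection between the optimal $z$ in (8) and the equilibria of the auction.**

**Removing the abstention assumption.** Make each bidder abstain with an extra independent probability $\varepsilon/(8n)$. This changes every winning probability by at most $\varepsilon/8$. It therefore changes every gain from deviating by at most $\varepsilon/4$.

**Precision.** Let $N$ be the total number of values. Round the $c_{itk}$ and $\mu_{it}$ to rationals within $2^{-p}$. The masses and the margins in (9) are logarithms of rationals greater than $1$ with polynomial bit-length. So, for polynomially large $p$, the rounded masses are positive and (9) still holds.

Solve the rounded program exactly. Its solution is an ordered equilibrium of the rounded game. Rescale each player's vector to its true mass $\mu_{it}$. Supports are unchanged, and each true $f_{itk}$ is within $(N+1)2^{-p}$ of its value in the rounded solution.

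Every used bid thus has log-utility within $2(N+1)2^{-p}$ of optimal. Utilities are at most $1$, so the same bound holds for utilities. Choose $p$ to make this at most $\varepsilon/4$. Finally, evaluate the probabilities given by (10) to polynomially many bits, keeping zero probabilities at zero. ∎

### 6.2 Proof of Theorem 4(b)

Put $a=\varepsilon/4$ and $b_k=r+ka$ for $k\ge0$. For $k\ge1$, round each value $v\in(b_k,b_{k+1}]$ down to $\bar v=b_k$. Treat values at most $b_1$ as abstaining. By part (a), compute an $a$-equilibrium of the priority auction with these values and the bids $b_1,b_2,\dots$ that lie in $[0,1]$.

In the real auction, bidder $i$ bids $b_k-ia/(n+1)$ when told to bid $b_k$. Values in $[r,b_1]$ bid $r$. Bids above $r$ by different bidders never tie, and they are ranked exactly as in the priority auction. So each value earns at least what its rounded value earns in the discrete auction.

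Consider a deviation by value $v$ to a bid $b\in[b_{k-1},b_k)$. If $v\le b_{k+1}$, it earns at most $2a$. Otherwise $\bar v\ge b_{k+1}$. The bid $b$ loses to every rival told to bid $b_{k+1}$ or more, so it wins with probability at most $H_{i,k+1}(x)$. It therefore earns at most $(\bar v-b_{k+1})H_{i,k+1}(x)+3a$. In both cases the gain is at most $4a=\varepsilon$. ∎

## 7. Limits of the results

1. Theorems 1 and 2 and Corollary 3 need $\Gamma>0$. Their constants are polynomial in $1/\Gamma$, which can be exponential in $n$. They do not cover a zero floor, which [1, 3] treat for symmetric play. Theorem 4 has no such restriction.
2. Theorem 2 concerns the strategic form, where a deviation may depend on the whole recommended strategy. We do not settle the weaker notion in which it depends only on the realized value and bid.
3. Theorem 4 does not settle the complexity of uniform tie-breaking on an arbitrary finite bid set.
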